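\documentclass[11pt, letterpaper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\newcommand\E{\mathop{\mathbb{E}}}
\newcommand\R{\mathbb{R}}
\newcommand\eps{\varepsilon}
\newcommand\G{\mathcal{G}}
\newcommand\supp{{\sf supp}}
\newcommand\ctop{c_d^{\sf top}}
\newcommand\caff{c_d^{\sf aff}}
\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}

\title{An Exponential Bound for Topological Overlap from Local Correction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The first selection lemma states that for any $n$ points in $\R^d$, some point of the space lies in a $c_d>0$ fraction of the $d$-simplices they span. Gromov showed that this remains true when the simplices are drawn by an arbitrary continuous map. His lower bound on $c_d$ has the form $2^{-\Theta(d\log d)}$, whereas the best known upper bound has the form $2^{-\Theta(d)}$. It has been an open problem which of these is the true rate of decay.

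We show that the decay is exponential. For every continuous map from a simplex to a metric space of dimension at most $d$, some point lies in the images of at least a $2^{-8(d+1)}$ fraction of the $d$-faces. The same bound holds in the colorful setting, where the $d+1$ vertices are drawn from different distributions. As a consequence, convex sets in $\R^d$ have weak $\eps$-nets of size at most $(256/\eps)^{d+1}$.

The proof adapts the approach of Kaufman and Minzer to optimal testing of Reed-Muller codes. We regard the faces that cover a given point as failed tests. If there are few of them, then in almost every slightly larger face they are concentrated on a few vertices. We correct locally by moving away from these vertices, and iterate until we contradict Brouwer's fixed point theorem.
\end{abstract}

\section{Introduction}
Point selection theorems assert that the simplices spanned by a finite set of points must overlap heavily somewhere. They are a basic tool of discrete geometry, and they underlie the existence of weak $\eps$-nets for convex sets~\cite{ABFK}. Gromov~\cite{Gromov} discovered that the simplices need not be straight for this to hold, and his theorem became one of the starting points of the theory of high dimensional expanders~\cite{FGLNP,DKW,EK}.

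This paper asks how the amount of overlap depends on the dimension. Gromov's argument rests on the coboundary expansion of the simplex, which is the soundness of a certain local test~\cite{KL}. It applies this property one dimension at a time, and the losses multiply to about $(d+1)!$. We avoid the induction on the dimension by following a plan that Kaufman and Minzer~\cite{KM} introduced for low degree testing: study the structure of the set of failed tests, and use it to perform local correction.

\subsection{Overlap of simplices}
For a finite set $\Omega$, let $\Delta_\Omega$ be the simplex of probability vectors on $\Omega$. For $A\subseteq\Omega$, let $\Delta_A\subseteq\Delta_\Omega$ consist of the vectors supported on $A$. When $|A|=d+1$ we call $\Delta_A$ a $d$-face.

\begin{definition}
The topological overlap constant $\ctop$ is the largest $c$ with the following property. For every continuous $f\colon\Delta_{[n]}\to\R^d$, some point of $\R^d$ lies in the images of at least $(c-o(1))\binom{n}{d+1}$ of the $d$-faces, where $o(1)$ refers to $n\to\infty$. The constant $\caff$ is defined in the same way using only affine maps $f$.
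\end{definition}

Clearly $\ctop\leq\caff$. The statement $\caff>0$ is the first selection lemma. Boros and F\"uredi~\cite{BF} proved it in the plane, with the constant $2/9$. B\'ar\'any~\cite{Barany} proved it in all dimensions with the constant $(d+1)^{-d}$, which Wagner~\cite{Wagner} improved by a factor of about $d$. In the next theorem, the lower bound is due to Gromov~\cite{Gromov} and the upper bound to Bukh, Matou\v{s}ek and Nivasch~\cite{BMN}, who conjectured that it is the value of $\caff$.

\begin{thm}[\cite{Gromov,BMN}]\label{thm:known}
For all $d\geq 1$,
\[
\frac{2d}{(d+1)\,(d+1)!}\leq\ctop\leq\caff\leq\frac{(d+1)!}{(d+1)^{d+1}}.
\]
\end{thm}

The left hand side is $2^{-\Theta(d\log d)}$ and the right hand side is $e^{-(1-o(1))d}$. Karasev~\cite{Karasev} found a short proof of Gromov's bound. Matou\v{s}ek and Wagner~\cite{MW} and Kr\'al', Mach and Sereni~\cite{KMS} sharpened the combinatorial part of Gromov's method, which improves the constant for $d=3$ in particular. To our knowledge, every lower bound so far has the form $2^{-\Theta(d\log d)}$, even for affine maps.

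Our main result shows that the upper bound has the right form. Here and below, the dimension of a metric space is its covering dimension.

\begin{thm}\label{thm:main}
Let $d\geq1$, let $Y$ be a metric space of dimension at most $d$, and let $\nu$ be a probability measure on a finite set $\Omega$. For every continuous $f\colon\Delta_\Omega\to Y$ there is $z\in Y$ such that
\[
\Pr_{\omega_1,\ldots,\omega_{d+1}\sim\nu}\left[z\in f\big(\Delta_{\{\omega_1,\ldots,\omega_{d+1}\}}\big)\right]\geq 2^{-8(d+1)},
\]
where the $\omega_i$ are independent.
\end{thm}

Take $\nu$ to be uniform on $[n]$, with $n\geq d+1$. If we complete $\{\omega_1,\ldots,\omega_{d+1}\}$ at random to a set of size $d+1$, we get a uniformly random $d$-face, and its image can only be larger. This gives the following.

\begin{corollary}\label{cor:main}
For all $n\geq d+1$ and every continuous $f\colon\Delta_{[n]}\to\R^d$, some point lies in the images of at least $2^{-8(d+1)}\binom{n}{d+1}$ of the $d$-faces. Consequently, both $\ctop$ and $\caff$ are $2^{-\Theta(d)}$.
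\end{corollary}

We have not optimized the constant $8$, and as stated the bound overtakes Gromov's at around $d=700$. We do not determine the base of the exponent, so the exact conjecture of~\cite{BMN} remains open.

\subsection{Colorful overlap and weak nets}
In the colorful version of the problem, each vertex of the random simplex has its own distribution. For measures on $\R^d$, Karasev~\cite{Karasev} proved the lower bound $1/(d+1)!$, and Jiang~\cite{Jiang} raised it to the lower bound of Theorem~\ref{thm:known}. One more round of our correction procedure handles this case as well.

\begin{thm}\label{thm:color}
Let $d\geq1$, let $Y$ be a metric space of dimension at most $d$, and let $\nu_1,\ldots,\nu_{d+1}$ be probability measures on a finite set $\Omega$. For every continuous $f\colon\Delta_\Omega\to Y$ there is $z\in Y$ such that, for independent $\omega_i\sim\nu_i$,
\[
\Pr\left[z\in f\big(\Delta_{\{\omega_1,\ldots,\omega_{d+1}\}}\big)\right]\geq 2^{-8(d+1)}.
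\]
\end{thm}

A weak $\eps$-net for a finite set $P\subseteq\R^d$ is a set of points that meets every convex set containing at least $\eps|P|$ points of $P$. The greedy argument of Alon, B\'ar\'any, F\"uredi and Kleitman~\cite{ABFK} turns Theorem~\ref{thm:main} into the following bound.

\begin{corollary}\label{cor:nets}
For all $\eps\in(0,1]$, every nonempty finite $P\subseteq\R^d$ has a weak $\eps$-net of size at most $(256/\eps)^{d+1}$.
\end{corollary}

For fixed $d$, a better dependence on $\eps$ is known; see~\cite{Rubin}. The corollary is of interest when $\eps$ is fixed and $d$ grows. It then gives $2^{O(d)}$, while the same argument with Theorem~\ref{thm:known} gives $2^{O(d\log d)}$. In this regime Matou\v{s}ek~\cite{Matousek} proved a lower bound of $2^{\Omega(\sqrt d)}$ for $\eps=1/50$.

\subsection{Shadows and zoom-ins}
We recall the argument of Kaufman and Minzer~\cite{KM}. They consider the set $S$ of flats on which a given function fails the low degree test. The upper shadow of $S$, which consists of the flats of one more dimension that contain a member of $S$, is not much larger than $S$. For a small set this means poor expansion. Global hypercontractivity then shows that $S$ is dense on a \emph{zoom-in}, the set of all flats through one point. They pass to a somewhat larger flat in which every failed test goes through that point, repair the function there, and repeat.

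In our setting there is a set $S_z$ of erroneous faces for each point $z$ of the target, namely the faces whose image contains $z$. Write $k=d+1$, and suppose that $S_z$ has measure $\eps$. Its upper shadow on sets of $5k$ vertices has measure at most $13^k\eps$, which is still small if $\eps$ is below a suitable exponential threshold.

Now look at the erroneous faces inside a random sample of $5k$ vertices. We call them \emph{pseudo-random} if they support a distribution that gives every zoom-in probability at most $1/4$. If they are not pseudo-random, then by duality they are fractionally covered by zoom-ins of total weight less than $4$. Our expansion statement, Theorem~\ref{thm:expansion}, implies that the pseudo-random case has probability only $2^{O(k)}\eps^4$.

\begin{remark}
Two comments on the relation to earlier work.
\begin{enumerate}
\item From~\cite{KM} we take the plan of the proof, and none of its lemmas is used as a black box. Theorem~\ref{thm:expansion} plays the role that global hypercontractivity (see~\cite{KLLM}) plays there. Its proof uses likelihood ratios in place of Fourier analysis.
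\item If the distribution on erroneous faces is fixed in advance, then Theorem~\ref{thm:expansion} follows from the inequalities of Shearer~\cite{CGFS} and Finner~\cite{Finner}. We need to let the distribution depend on the sample. For that we run the chain rule proof of Shearer's inequality pointwise.
\end{enumerate}
\end{remark}

\subsection{Our techniques}
Suppose that every $S_z$ is small. Our goal is to choose, continuously in $z$, a point $\phi(z)$ lying in a face that is not erroneous for $z$. We call such a map an \emph{escape}. An escape satisfies $f(\phi(z))\neq z$ for all $z$, and this contradicts Brouwer's theorem. We build one in three steps.

\paragraph{Locating the errors.} We define a new instance whose vertices are blocks of $5k$ old vertices. A point $x$ of the new simplex selects about $5k$ old vertices, by taking from each block $u$ a prefix of length about $5kx_u$. A new face is erroneous if, for one of its selections, the old erroneous faces are pseudo-random. A face has only $2^{O(k)}$ selections. This count replaces the $(d+1)!$ flags of a simplex that appear in the earlier proofs. Hence the new instance has error $2^{O(k)}\eps^4$.

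\paragraph{Correcting the errors.} An escape for the new instance provides, for each $z$, at least $4k$ candidate vertices and a fractional cover of their erroneous faces of weight less than $4$. Fractional covers can be averaged, so we may choose them continuously in $z$ at no cost. We discard the candidates of weight at least $1/k$. This destroys all erroneous faces and leaves at least one candidate. Since the target has dimension at most $d$, we can interpolate between the remaining candidates using at most $d+1$ of them at a time.

\paragraph{Iterating.} If $\eps<2^{-8k}$, then repeating the construction drives the error to $0$. Eventually a single vertex is good for all $z$, and a constant map is an escape. In~\cite{KM} each round repairs one point. Here a round treats all points at once, and the bookkeeping resembles multi-scale arguments in fault tolerant computation, such as~\cite{Gacs}.

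\section{Preliminaries}
Throughout, $d\geq 1$ and $k=d+1$. From now on, a \emph{face} of a finite set $\Omega$ is a nonempty subset of $\Omega$ of size at most $k$. The vertex of $\Delta_\Omega$ corresponding to $\omega\in\Omega$ is denoted by $e_\omega$.

\subsection{Covers and dimension}
A metric space has dimension at most $d$ if every finite open cover has a finite open refinement in which each point lies in at most $d+1$ sets. The space $\R^d$ has dimension $d$, and passing to a closed subspace does not increase the dimension~\cite{Engelking}. The letter $K$ always denotes a nonempty compact metric space of dimension at most $d$. The dimension enters only through the following standard fact. (Karasev~\cite{Karasev2} proved a centerpoint theorem for targets of the same generality.)

\begin{lemma}\label{lem:dimension}
Let $(U_w)_{w\in W}$ be a finite open cover of $K$. There are continuous functions $\theta_w\colon K\to[0,1]$ with sum $1$, such that $\theta_w$ vanishes outside $U_w$, and at each point at most $k$ of them are nonzero.
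\end{lemma}
\begin{proof}
Take a finite open refinement in which each point lies in at most $k$ sets, and a partition of unity subordinate to it. Assign each set of the refinement to one $U_w$ containing it, and let $\theta_w$ be the sum of the functions assigned to $U_w$.
\end{proof}

\subsection{Error patterns and their shadows}
\begin{definition}
Let $(\Omega,\nu)$ be a finite probability space. An \emph{error pattern} over $\Omega$ is a collection $S=(S_z)_{z\in K}$ of sets of faces of $\Omega$ with the following properties.
\begin{enumerate}
\item If $A\subseteq B$ are faces and $A\in S_z$, then $B\in S_z$.
\item Every $z\in K$ has a neighbourhood in which all points $z'$ satisfy $S_{z'}\subseteq S_z$.
\end{enumerate}
We write $\mu(S_z)=\Pr[\{\omega_1,\ldots,\omega_k\}\in S_z]$ for independent $\omega_i\sim\nu$, and $\eps(S)=\max_z\mu(S_z)$.

An \emph{escape} from $S$ is a continuous map $\phi\colon K\to\Delta_\Omega$ such that for every $z\in K$, the set $\supp(\phi(z))$ is a face that does not belong to $S_z$.
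\end{definition}

The maximum exists because there are only finitely many distinct sets $S_z$.

\begin{lemma}\label{lem:brouwer}
Let $f\colon\Delta_\Omega\to Y$ be a continuous map to a metric space of dimension at most $d$, and let $K=f(\Delta_\Omega)$. For $z\in K$, let $S^f_z$ be the set of faces $A$ with $z\in f(\Delta_A)$. Then $S^f$ is an error pattern, and there is no escape from it.
\end{lemma}
\begin{proof}
The set $K$ is compact, hence closed in $Y$, so its dimension is at most $d$. The first property of an error pattern is clear. The second holds because the finitely many sets $f(\Delta_A)$ are closed.

Suppose that $\phi$ is an escape. By Brouwer's theorem, $\phi\circ f\colon\Delta_\Omega\to\Delta_\Omega$ has a fixed point $y$. Let $z=f(y)$ and $A=\supp(\phi(z))$. Then $y=\phi(z)\in\Delta_A$, so $z\in f(\Delta_A)$. Thus $A\in S^f_z$, a contradiction.
\end{proof}

For integers $a\geq2$ we will use the estimate
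\begin{equation}\label{eq:binom}
\sum_{j=0}^{k}\binom{ak}{j}\leq\left(\frac{a^a}{(a-1)^{a-1}}\right)^k .
\end{equation}
To see it, include each element of $[ak]$ in a random set independently with probability $1/a$. Each set of size at most $k$ is then obtained with probability at least $a^{-k}(1-1/a)^{(a-1)k}$. The right hand side of~\eqref{eq:binom} is at most $13^k$ for $a=5$, and at most $15^k$ for $a=6$.

The next lemma bounds the upper shadow of $S_z$, counted with multiplicity.

\begin{lemma}\label{lem:shadow}
Let $S$ be an error pattern, let $z\in K$, and let $X_1,\ldots,X_{5k}\sim\nu$ be independent. The expected number of sets $H\subseteq[5k]$ with $1\leq|H|\leq k$ and $\{X_i : i\in H\}\in S_z$ is at most $13^k\mu(S_z)$.
\end{lemma}
\begin{proof}
Fix $H$. If $\{X_i: i\in H\}$ is in $S_z$, then it stays in $S_z$ after we add $k-|H|$ fresh samples. So this event has probability at most $\mu(S_z)$. Now sum over $H$ using~\eqref{eq:binom}.
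\end{proof}

\subsection{Pseudo-random families and expansion}
Let $W$ be a finite set, whose elements we call \emph{positions}. The zoom-in at $w\in W$ is the collection of subsets of $W$ that contain $w$.

\begin{definition}
A family $\G$ of nonempty subsets of $W$ is \emph{pseudo-random} if there is a probability distribution $\pi$ on $\G$ such that $\Pr_{H\sim\pi}[w\in H]\leq 1/4$ for all $w\in W$.
\end{definition}

The empty family is not pseudo-random, and a family that contains a pseudo-random family is itself pseudo-random. The following theorem says that rare local events almost never occur in a pseudo-random arrangement. We prove it in Appendix~\ref{sec:appendix}.

\begin{thm}\label{thm:expansion}
Let $X_1,\ldots,X_m$ be independent random variables with finite ranges. Let $\mathcal{H}$ be a family of nonempty subsets of $[m]$, and for each $H\in\mathcal{H}$ let $E_H$ be an event determined by $(X_i)_{i\in H}$. Let $\G$ be the random family of those $H\in\mathcal{H}$ for which $E_H$ occurs. Then
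\[
\Pr[\G\text{ is pseudo-random}]\leq 2^m\big(\E|\G|\big)^4.
\]
\end{thm}

Families that are not pseudo-random are covered by a few zoom-ins in the fractional sense, and the cover can be chosen to vary continuously.

\begin{lemma}\label{lem:cover}
For each $z\in K$, let $\G_z$ be a family of nonempty subsets of $W$ that is not pseudo-random. Suppose that every $z$ has a neighbourhood in which all points $z'$ satisfy $\G_{z'}\subseteq\G_z$. Then there are continuous functions $t_w\colon K\to[0,\infty)$, for $w\in W$, such that for every $z\in K$,
\[
\sum_{w\in W}t_w(z)<4
\qquad\text{and}\qquad
\sum_{w\in H}t_w(z)\geq1\quad\text{for all }H\in\G_z .
\]
\end{lemma}
\begin{proof}
First fix $z$. We find a vector $t^z\in[0,\infty)^W$ that satisfies the two conditions at $z$. If $\G_z$ is empty, take $t^z=0$. Otherwise, the minimax theorem gives
\[
v:=\min_{\pi}\max_{w\in W}\Pr_{H\sim\pi}[w\in H]=\max_{p}\min_{H\in\G_z}\sum_{w\in H}p_w,
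\]
where $\pi$ ranges over distributions on $\G_z$ and $p$ over distributions on $W$. Since $\G_z$ is not pseudo-random, $v>1/4$. Take $t^z=p/v$ for an optimal $p$.

Let $O_z$ be an open neighbourhood of $z$ on which $\G_{z'}\subseteq\G_z$. The vector $t^z$ satisfies both conditions at every point of $O_z$. Choose a finite subcover $O_{z_1},\ldots,O_{z_s}$ of $K$ and a subordinate partition of unity $\psi_1,\ldots,\psi_s$. Both conditions are preserved under convex combinations, so $t(z)=\sum_j\psi_j(z)t^{z_j}$ is as required.
\end{proof}

\section{Topological overlap: proof of Theorem~\ref{thm:main}}\label{sec:main}
In this section we prove the following statement about general error patterns.

\begin{thm}\label{thm:escape}
If $S$ is an error pattern with $\eps(S)<2^{-8k}$, then there is an escape from $S$.
\end{thm}

Together with Lemma~\ref{lem:brouwer}, it shows that $\eps(S^f)\geq2^{-8k}$, which is Theorem~\ref{thm:main}.

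\subsection{Step 1: locating the errors inside blocks}
Let $S$ be an error pattern over $(\Omega,\nu)$, and let $N=5k$. A \emph{block} is a sequence $u=(u(1),\ldots,u(N))$ in $\Omega'=\Omega^N$. We give $\Omega'$ the product measure $\nu^N$. The set of positions is $W=\Omega'\times[N]$, and the position $(u,r)$ carries the label $\lambda(u,r)=u(r)\in\Omega$. For $Q\subseteq W$ and $z\in K$, the erroneous subsets of $Q$ are
\[
\G_z(Q)=\{H\subseteq Q \;:\; 1\leq|H|\leq k,\ \lambda(H)\in S_z\}.
\]
A \emph{selection} from a face $A$ of $\Omega'$ is a set of the form
\[
Q=\{(u,r)\;:\;u\in A,\ 1\leq r\leq n_u\},
\]
where the $n_u$ are nonnegative integers with $\sum_{u\in A}n_u\leq N$. Define $S'_z$ to be the set of faces $A$ of $\Omega'$ that have a selection $Q$ for which $\G_z(Q)$ is pseudo-random.

\begin{proposition}\label{prop:locate}
The collection $S'=(S'_z)_{z\in K}$ is an error pattern over $\Omega'$, the set $S'_z$ depends on $z$ only through $S_z$, and
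\[
\eps(S')\leq 2^{24k}\eps(S)^4 .
\]
\end{proposition}
\begin{proof}
A selection from $A$ is also a selection from every face containing $A$, which gives the first property of an error pattern. The set $S'_z$ is defined in terms of $S_z$ alone, and $S_{z'}\subseteq S_z$ implies $S'_{z'}\subseteq S'_z$. This gives the second property.

Fix $z$, and let $u_1,\ldots,u_k$ be independent random blocks. For a vector $\vec m=(m_1,\ldots,m_k)$ of nonnegative integers with sum $N$, consider the $N$ pairs $(j,r)$ with $1\leq r\leq m_j$, and label $(j,r)$ by $u_j(r)$. Let $B_{\vec m}$ be the event that the nonempty sets of at most $k$ pairs whose set of labels is in $S_z$ form a pseudo-random family. The $N$ labels are independent samples from $\nu$. Hence Theorem~\ref{thm:expansion} and Lemma~\ref{lem:shadow} give
\[
\Pr[B_{\vec m}]\leq 2^{5k}\big(13^k\eps(S)\big)^4 .
\]

Suppose that $A=\{u_1,\ldots,u_k\}$ is in $S'_z$, and let $Q$ be a selection that shows this, with lengths $(n_u)_{u\in A}$. Enlarging $Q$ keeps $\G_z(Q)$ pseudo-random, so we may assume that $\sum n_u=N$. Set $m_j=n_{u_j}$ if $j$ is the first index at which the block $u_j$ appears, and $m_j=0$ otherwise. Then $(j,r)\mapsto(u_j,r)$ is a label preserving bijection onto $Q$, so $B_{\vec m}$ occurs.

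The number of vectors $\vec m$ is $\binom{6k-1}{k-1}\leq\binom{6k}{k}\leq15^k$, by~\eqref{eq:binom}. The union bound gives
\[
\mu(S'_z)\leq\big(15\cdot2^5\cdot13^4\big)^k\eps(S)^4,
\]
and $15\cdot2^5\cdot13^4=13709280<2^{24}$.
\end{proof}

\subsection{Step 2: correcting the errors}
\begin{proposition}\label{prop:correct}
If there is an escape from $S'$, then there is an escape from $S$.
\end{proposition}

Let $\phi'\colon K\to\Delta_{\Omega'}$ be an escape from $S'$, and denote its coordinates by $x_u(z)$. Define
\[
Q(z)=\{(u,r)\in W\;:\;r\leq Nx_u(z)\},\qquad\qquad \G_z=\G_z(Q(z)).
\]

\begin{claim}\label{claim:usc}
The families $\G_z$ satisfy the hypotheses of Lemma~\ref{lem:cover}.
\end{claim}
\begin{proof}
The set $Q(z)$ is a selection from the face $\supp(\phi'(z))$, with $n_u=\lfloor Nx_u(z)\rfloor$. This face is not in $S'_z$, so $\G_z$ is not pseudo-random.

Each of the finitely many conditions $r>Nx_u(z)$ is open in $z$, so $Q(z')\subseteq Q(z)$ for all $z'$ close enough to $z$. We also have $S_{z'}\subseteq S_z$ for all $z'$ close enough to $z$. When both hold, $\G_{z'}\subseteq\G_z$.
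\end{proof}

Let $t_w$ be the functions given by Lemma~\ref{lem:cover}. For a position $w=(u,r)$, define the open set
\[
U_w=\{z\in K\;:\;r<Nx_u(z)\ \text{ and }\ t_w(z)<1/k\}.
\]

\begin{claim}\label{claim:covers}
The sets $U_w$ cover $K$.
\end{claim}
\begin{proof}
Fix $z$. For each $u\in\supp(\phi'(z))$, at least $Nx_u(z)-1$ of the indices $r\in[N]$ satisfy $r<Nx_u(z)$. The support has at most $k$ elements, so at least $N-k=4k$ positions satisfy the first condition in the definition of $U_w$. Since $\sum_w t_w(z)<4$, fewer than $4k$ positions violate the second condition. Hence some position satisfies both.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:correct}]
Apply Lemma~\ref{lem:dimension} to the cover $(U_w)$, and define the continuous map
\[
\phi(z)=\sum_{w\in W}\theta_w(z)\,e_{\lambda(w)} .
\]
Fix $z$ and let $H=\{w:\theta_w(z)>0\}$. Then $1\leq|H|\leq k$, so $\supp(\phi(z))=\lambda(H)$ is a face. We have $z\in U_w$ for all $w\in H$. Therefore $H\subseteq Q(z)$ and
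\[
\sum_{w\in H}t_w(z)<\frac{|H|}{k}\leq1 .
\]
By Lemma~\ref{lem:cover}, $H\notin\G_z$. This means that $\lambda(H)\notin S_z$, so $\phi$ is an escape from $S$.
\end{proof}

\subsection{Iterating the correction}
\begin{proof}[Proof of Theorem~\ref{thm:escape}]
Let $S^{(0)}=S$ and $S^{(j+1)}=(S^{(j)})'$, and put $\eta_j=2^{8k}\eps(S^{(j)})$. We have $\eta_0<1$, and Proposition~\ref{prop:locate} gives $\eta_{j+1}\leq\eta_j^4$. Hence $\eps(S^{(j)})$ tends to $0$.

Let $M$ be the number of distinct sets among the $S_z$. Since $S^{(j)}_z$ is determined by $S_z$, there are at most $M$ distinct sets $S^{(j)}_z$ for each $j$. Choose $j$ with $M\cdot\eps(S^{(j)})<1$. By the union bound, some face $A$ belongs to none of the sets $S^{(j)}_z$. The constant map to the barycenter of $\Delta_A$ is then an escape from $S^{(j)}$. Applying Proposition~\ref{prop:correct} $j$ times gives an escape from $S$.
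\end{proof}

This completes the proof of Theorem~\ref{thm:main}. We now deduce the bound on weak nets, following~\cite{ABFK}.

\begin{proof}[Proof of Corollary~\ref{cor:nets}]
Start with $T=\emptyset$, and call a tuple in $P^k$ pierced if its convex hull meets $T$. Suppose that a convex set $C$ with $|C\cap P|\geq\eps|P|$ misses $T$. Then no tuple in $(C\cap P)^k$ is pierced. Apply Theorem~\ref{thm:main} to the uniform measure on $C\cap P$ and the affine map that sends each vertex to the corresponding point. It gives a point lying in the convex hulls of at least $2^{-8k}\eps^k|P|^k$ of these tuples, and we add this point to $T$. There are $|P|^k$ tuples in total, so the process stops after at most $(2^8/\eps)^k$ steps. When it stops, $T$ is a weak $\eps$-net.
\end{proof}

\section{Colorful overlap: proof of Theorem~\ref{thm:color}}
Let $K=f(\Delta_\Omega)$ and $S=S^f$ be as in Lemma~\ref{lem:brouwer}. Assume towards a contradiction that for every $z\in K$,
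\begin{equation}\label{eq:assume}
\Pr_{\omega_1\sim\nu_1,\ldots,\omega_k\sim\nu_k}\big[\{\omega_1,\ldots,\omega_k\}\in S_z\big]<2^{-8k}.
\end{equation}
We construct an escape from $S$, which contradicts Lemma~\ref{lem:brouwer}. We perform one round of correction that takes the colors into account, and leave the remaining rounds to Theorem~\ref{thm:escape}. The new requirement is that a candidate of every color must survive. To meet it, we replace prefixes by staircases.

\subsection{Colored blocks}
Fix an integer $n$ with $k^2/n\leq2^{-10k}$. In this section, a block $u$ consists of a \emph{priority} in $[n]$ and of entries $u(i,r)\in\Omega$ for $i\in[k]$ and $r\in[4]$. Let $\Omega'$ be the set of blocks. In a random block, the priority is uniform, $u(i,r)\sim\nu_i$, and all of these are independent. Fix a linear order on $\Omega'$ in which blocks of smaller priority come first.

The set of positions is $W=\Omega'\times[k]\times[4]$. The position $(u,i,r)$ has \emph{color} $i$ and label $\lambda(u,i,r)=u(i,r)$. A set of positions is \emph{rainbow} if it contains exactly one position of each color. A \emph{staircase} of a face $A$ of $\Omega'$ is a subset $L\subseteq A\times[k]$ that is a chain in the product order. Define
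\[
\G_z(L)=\{H\subseteq L\times[4]\;:\;H\text{ is rainbow and }\lambda(H)\in S_z\},
\]
and let $S'_z$ be the set of faces of $\Omega'$ that have a staircase $L$ for which $\G_z(L)$ is pseudo-random. A staircase of $A$ is a staircase of every face containing $A$, and $S_{z'}\subseteq S_z$ implies $S'_{z'}\subseteq S'_z$. So $S'$ is an error pattern over $\Omega'$.

\begin{claim}\label{claim:color_small}
$\eps(S')<2^{-8k}$.
\end{claim}
\begin{proof}
Fix $z$, and let $A$ be the face formed by $k$ independent random blocks. With probability at least $1-k^2/n$ their priorities are distinct. Condition on distinct values of the priorities. This fixes the order of the blocks and identifies $A\times[k]$ with the grid $[k]\times[k]$. The entries of the blocks keep their distribution.

Every staircase is contained in a maximal chain of the grid. There are $\binom{2k-2}{k-1}\leq4^k$ maximal chains, each with $2k-1$ cells. Fix one of them, $L$, and let $c_i$ be its number of cells of color $i$. The set $L\times[4]$ has at most $8k$ positions, and their labels are independent. By the AM-GM inequality, it has $\prod_i(4c_i)\leq8^k$ rainbow subsets. Thus~\eqref{eq:assume} gives $\E|\G_z(L)|\leq8^k2^{-8k}=2^{-5k}$. By Theorem~\ref{thm:expansion} and the union bound,
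\[
\mu(S'_z)\leq\frac{k^2}{n}+4^k\cdot2^{8k}\cdot2^{-20k}\leq2\cdot2^{-10k}<2^{-8k}.\qedhere
\]
\end{proof}

\subsection{The correction step}
By Claim~\ref{claim:color_small} and Theorem~\ref{thm:escape}, there is an escape $\phi'$ from $S'$. Denote its coordinates by $x_u(z)$. Divide $[0,1]$ into consecutive intervals of lengths $x_u(z)$, following the order of $\Omega'$. Let $y_{u,i}(z)$ be the length of the intersection of the interval of $u$ with $[\frac{i-1}{k},\frac ik]$. This is a continuous function of $z$. Put $\delta=1/(2k^2)$ and
\[
L(z)=\{(u,i)\;:\;y_{u,i}(z)\geq\delta\}.
\]
If $(u,i),(u',i')\in L(z)$ and $u<u'$, then $i\leq i'$. So $L(z)$ is a staircase of $\supp(\phi'(z))$, and therefore $\G_z(L(z))$ is not pseudo-random. For $z'$ close enough to $z$ we have $L(z')\subseteq L(z)$ and $S_{z'}\subseteq S_z$. Hence Lemma~\ref{lem:cover} applies to the families $\G_z(L(z))$, and it gives functions $t_w$.

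Let $\ell_i(z)$ be the sum of $t_w(z)$ over all positions of color $i$, and let
\[
\gamma(z)=\frac1k\Big(1-\frac14\sum_{i=1}^k\ell_i(z)\Big)>0 .
\]
For a position $w=(u,i,r)$ and a rainbow set $H$, define the open sets
\[
U_w=\Big\{z\in K\;:\;y_{u,i}(z)>\delta\ \text{ and }\ t_w(z)<\frac{\ell_i(z)}{4}+\gamma(z)\Big\},
\qquad\qquad U_H=\bigcap_{w\in H}U_w .
\]

\begin{claim}\label{claim:color_cover}
Let $z\in K$.
\begin{enumerate}
\item For every color $i$, there is a position $w$ of color $i$ with $z\in U_w$.
\item If $H$ is rainbow and $z\in U_H$, then $\lambda(H)\notin S_z$.
\end{enumerate}
\end{claim}
\begin{proof}
For a fixed $i$, the numbers $y_{u,i}(z)$ have sum $1/k$, and at most $k$ of them are nonzero. So some $u$ has $y_{u,i}(z)\geq1/k^2>\delta$. One of the four positions $w=(u,i,r)$ has $t_w(z)\leq\ell_i(z)/4$, which proves the first item.

For the second item, $z\in U_H$ implies that $H\subseteq L(z)\times[4]$ and
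\[
\sum_{w\in H}t_w(z)<\frac14\sum_{i=1}^k\ell_i(z)+k\gamma(z)=1.
\]
Thus $H\notin\G_z(L(z))$, and so $\lambda(H)\notin S_z$.
\end{proof}

It remains to interpolate using at most one position of each color. We do this by passing to a barycentric subdivision, which is the standard route to Ostrand's colored covers~\cite{Ostrand}.

\begin{proof}[Proof of Theorem~\ref{thm:color}]
By the first item of Claim~\ref{claim:color_cover}, the sets $U_H$ cover $K$. Let $\theta_H$ be the functions that Lemma~\ref{lem:dimension} gives for this cover. For a collection $\mathcal{A}$ of rainbow sets with $1\leq|\mathcal{A}|\leq k$, define the continuous function
\[
b_{\mathcal{A}}(z)=|\mathcal{A}|\cdot\max\Big(0,\ \min_{H\in\mathcal{A}}\theta_H(z)-\max_{H\notin\mathcal{A}}\theta_H(z)\Big).
\]
Fix $z$, and let $a_1\geq a_2\geq\cdots$ be the values $\theta_H(z)$ in decreasing order, so that $a_{k+1}=0$. If $a_j>a_{j+1}$, then exactly one collection of size $j$ has $b_{\mathcal{A}}(z)>0$, and its value is $j(a_j-a_{j+1})$. If $a_j=a_{j+1}$, there is no such collection. It follows that
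\[
\sum_{\mathcal{A}}b_{\mathcal{A}}(z)=\sum_{j=1}^k j(a_j-a_{j+1})=\sum_{j=1}^k a_j=1 .
\]

For each $\mathcal{A}$, choose one member of $\mathcal{A}$ once and for all, and let $w(\mathcal{A})$ be its position of color $|\mathcal{A}|$. Define the continuous map $\phi\colon K\to\Delta_\Omega$ by
\[
\phi(z)=\sum_{\mathcal{A}}b_{\mathcal{A}}(z)\,e_{\lambda(w(\mathcal{A}))}.
\]
For a given $z$, the positions $w(\mathcal{A})$ with $b_{\mathcal{A}}(z)>0$ have distinct colors. Each of them satisfies $z\in U_{w(\mathcal{A})}$, because $\theta_H(z)>0$ for all $H\in\mathcal{A}$. By the first item of Claim~\ref{claim:color_cover}, they extend to a rainbow set $H$ with $z\in U_H$. By the second item, $\lambda(H)\notin S_z$. The set $\supp(\phi(z))$ is contained in the face $\lambda(H)$, so it is a face that is not in $S_z$. Thus $\phi$ is an escape from $S$, contradicting Lemma~\ref{lem:brouwer}.
\end{proof}

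\section{Discussion and open questions}
Theorem~\ref{thm:escape} uses very little about the sets $S_z$ beyond their measure. In particular, it does not use the cocycle structure on which Gromov's proof is built. We end with some questions that this leaves open.
\begin{enumerate}
\item The base of the exponent. Both overlap constants lie between $256^{-(d+1)}$ and $e^{-(1-o(1))d}$. Is $e$ the right base, as the conjecture of~\cite{BMN} predicts for affine maps? Can the cocycle structure be combined with local correction to get closer to it?
\item Affine versus continuous maps. Corollary~\ref{cor:main} shows that $\log(1/\ctop)$ and $\log(1/\caff)$ have the same order. Are the two constants equal for all $d$?
\item Sparse complexes. Our blocks consist of independent vertices, which uses the fact that the complex is complete. Is there a version of the argument for high dimensional expanders~\cite{DKW,EK}, giving bounded degree complexes with topological overlap $2^{-O(d)}$?
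\item Weak nets in high dimension. For small fixed $\eps$, the size of the smallest weak $\eps$-net in the worst case is between $2^{\Omega(\sqrt d)}$ and $2^{O(d)}$. What is the correct exponent?
\end{enumerate}

\begin{thebibliography}{99}
\bibitem{ABFK} N.~Alon, I.~B\'ar\'any, Z.~F\"uredi and D.~J.~Kleitman. Point selections and weak $\eps$-nets for convex hulls. \emph{Combin. Probab. Comput.}, 1:189--200, 1992.
\bibitem{Barany} I.~B\'ar\'any. A generalization of Carath\'eodory's theorem. \emph{Discrete Math.}, 40:141--152, 1982.
\bibitem{BF} E.~Boros and Z.~F\"uredi. The number of triangles covering the center of an $n$-set. \emph{Geom. Dedicata}, 17:69--77, 1984.
\bibitem{BMN} B.~Bukh, J.~Matou\v{s}ek and G.~Nivasch. Stabbing simplices by points and flats. \emph{Discrete Comput. Geom.}, 43:321--338, 2010.
\bibitem{CGFS} F.~R.~K.~Chung, R.~L.~Graham, P.~Frankl and J.~B.~Shearer. Some intersection theorems for ordered sets and graphs. \emph{J. Combin. Theory Ser. A}, 43:23--37, 1986.
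\bibitem{DKW} D.~Dotterrer, T.~Kaufman and U.~Wagner. On expansion and topological overlap. \emph{Geom. Dedicata}, 195:307--317, 2018.
\bibitem{Engelking} R.~Engelking. \emph{Dimension Theory}. North-Holland, 1978.
\bibitem{EK} S.~Evra and T.~Kaufman. Bounded degree cosystolic expanders of every dimension. In \emph{STOC}, 2016.
\bibitem{Finner} H.~Finner. A generalization of H\"older's inequality and some probability inequalities. \emph{Ann. Probab.}, 20:1893--1901, 1992.
\bibitem{FGLNP} J.~Fox, M.~Gromov, V.~Lafforgue, A.~Naor and J.~Pach. Overlap properties of geometric expanders. \emph{J. Reine Angew. Math.}, 671:49--83, 2012.
\bibitem{Gacs} P.~G\'acs. Reliable computation with cellular automata. \emph{J. Comput. System Sci.}, 32:15--78, 1986.
\bibitem{Gromov} M.~Gromov. Singularities, expanders and topology of maps. Part 2: From combinatorics to topology via algebraic isoperimetry. \emph{Geom. Funct. Anal.}, 20:416--526, 2010.
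\bibitem{Jiang} Z.~Jiang. A slight improvement to the colored B\'ar\'any's theorem. \emph{Electron. J. Combin.}, 21(4), 2014.
\bibitem{Karasev} R.~Karasev. A simpler proof of the Boros--F\"uredi--B\'ar\'any--Pach--Gromov theorem. \emph{Discrete Comput. Geom.}, 47:492--495, 2012.
\bibitem{Karasev2} R.~Karasev. A topological central point theorem. \emph{Topology Appl.}, 159:864--868, 2012.
\bibitem{KL} T.~Kaufman and A.~Lubotzky. High dimensional expanders and property testing. In \emph{ITCS}, 2014.
\bibitem{KM} T.~Kaufman and D.~Minzer. Improved optimal testing results from global hypercontractivity. In \emph{FOCS}, 2022.
\bibitem{KLLM} P.~Keevash, N.~Lifshitz, E.~Long and D.~Minzer. Hypercontractivity for global functions and sharp thresholds. \emph{J. Amer. Math. Soc.}, 37:245--279, 2024.
\bibitem{KMS} D.~Kr\'al', L.~Mach and J.-S.~Sereni. A new lower bound based on Gromov's method of selecting heavily covered points. \emph{Discrete Comput. Geom.}, 48:487--498, 2012.
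\bibitem{Matousek} J.~Matou\v{s}ek. A lower bound for weak $\eps$-nets in high dimension. \emph{Discrete Comput. Geom.}, 28:45--48, 2002.
\bibitem{MW} J.~Matou\v{s}ek and U.~Wagner. On Gromov's method of selecting heavily covered points. \emph{Discrete Comput. Geom.}, 52:1--33, 2014.
\bibitem{Ostrand} P.~A.~Ostrand. Covering dimension in general spaces. \emph{General Topology and Appl.}, 1:209--221, 1971.
\bibitem{Rubin} N.~Rubin. Stronger bounds for weak epsilon-nets in higher dimensions. In \emph{STOC}, 2021.
\bibitem{Wagner} U.~Wagner. \emph{On $k$-Sets and Applications}. PhD thesis, ETH Z\"urich, 2003.
\end{thebibliography}

\appendix
\section{Proof of Theorem~\ref{thm:expansion}}\label{sec:appendix}
We condition on $\G$ being pseudo-random, and split the cost of this conditioning among the coordinates by the chain rule. A set $H$ for which the rare event $E_H$ occurs must carry a large cost. On the other hand, pseudo-randomness provides such a set that carries only about a quarter of the total.

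\subsection{Likelihood ratios}
Let $\nu_i$ be the distribution of $X_i$. We may assume that every value in the range of $X_i$ has positive probability. Let $\mathcal{E}$ be the set of outcomes $x=(x_1,\ldots,x_m)$ for which $\G$ is pseudo-random, and let $\beta=\Pr[\mathcal{E}]$. We may assume that $\beta>0$.

Let $P$ be the distribution of $(X_1,\ldots,X_m)$ conditioned on $\mathcal{E}$. Let $P_i(\cdot\mid x_{<i})$ be the distribution of the $i$th coordinate under $P$, given the previous coordinates. If $x_{<i}$ has probability $0$ under $P$, set $P_i(\cdot\mid x_{<i})=\nu_i$. For $x\in\mathcal{E}$, define
\[
q_i(x)=\frac{P_i(x_i\mid x_{<i})}{\nu_i(x_i)}>0 .
\]
By the chain rule, every $x\in\mathcal{E}$ satisfies
\begin{equation}\label{eq:chain}
\prod_{i=1}^m q_i(x)=\frac{P(x)}{\prod_{i}\nu_i(x_i)}=\frac1\beta .
\end{equation}

\begin{claim}\label{claim:hybrid}
Let $T\subseteq[m]$, and let $E$ be an event determined by the coordinates in $T$. Then
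\[
\E_{x\sim P}\Big[1_E(x)\prod_{i\in T}q_i(x)^{-1}\Big]\leq\Pr[E],
\]
where the probability on the right is under the original product distribution.
\end{claim}
\begin{proof}
Define a distribution $R$ by drawing the coordinates in order. For $i\in T$ draw $x_i$ from $\nu_i$, independently of the past, and for $i\notin T$ draw it from $P_i(\cdot\mid x_{<i})$. The left hand side of the claim equals
\[
\sum_{x\in\mathcal{E}\cap E}\ \prod_{i\in T}\nu_i(x_i)\prod_{i\notin T}P_i(x_i\mid x_{<i})=R(\mathcal{E}\cap E)\leq R(E).
\]
Under $R$, the coordinates in $T$ are independent with distributions $\nu_i$. Hence $R(E)=\Pr[E]$.
\end{proof}

For $x\in\mathcal{E}$, define
\[
F(x)=\sum_{H\in\mathcal{H}}1_{E_H}(x)\prod_{i\in H}q_i(x)^{-1},
\qquad\qquad
D(x)=\prod_{i=1}^m\max\big(1,q_i(x)^{-1}\big).
\]

\begin{corollary}\label{cor:moments}
We have $\E_{x\sim P}[F(x)]\leq\E|\G|$ and $\E_{x\sim P}[D(x)]\leq2^m$.
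\end{corollary}
\begin{proof}
For the first bound, apply Claim~\ref{claim:hybrid} to each $E_H$, and use $\sum_H\Pr[E_H]=\E|\G|$. For the second, note that
\[
D(x)\leq\prod_{i=1}^m\big(1+q_i(x)^{-1}\big)=\sum_{T\subseteq[m]}\prod_{i\in T}q_i(x)^{-1}.
\]
By Claim~\ref{claim:hybrid}, with $E$ the whole space, each of the $2^m$ terms has expectation at most $1$.
\end{proof}

\subsection{Using pseudo-randomness}
\begin{claim}\label{claim:pointwise}
For every $x\in\mathcal{E}$ we have $\beta\leq F(x)^4D(x)$.
\end{claim}
\begin{proof}
Let $a_i=\log\max(1,q_i(x))\geq0$. Since $\max(1,q)=q\cdot\max(1,q^{-1})$, equation~\eqref{eq:chain} gives $\sum_i a_i=\log(D(x)/\beta)$. Let $\pi$ be a distribution showing that $\G$ is pseudo-random at the outcome $x$. As the $a_i$ are nonnegative,
\[
\E_{H\sim\pi}\Big[\sum_{i\in H}a_i\Big]=\sum_{i=1}^m a_i\Pr_{H\sim\pi}[i\in H]\leq\frac14\log\frac{D(x)}{\beta}.
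\]
So there is $H\in\mathcal{H}$ such that $E_H$ occurs at $x$ and
\[
\prod_{i\in H}q_i(x)\leq\prod_{i\in H}\max(1,q_i(x))\leq\Big(\frac{D(x)}{\beta}\Big)^{1/4}.
\]
The term of this $H$ alone shows that $F(x)\geq(\beta/D(x))^{1/4}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:expansion}]
Take fifth roots in Claim~\ref{claim:pointwise} and average over $x\sim P$. By H\"older's inequality and Corollary~\ref{cor:moments},
\[
\beta^{1/5}\leq\E_{x\sim P}\big[F(x)^{4/5}D(x)^{1/5}\big]
\leq\Big(\E_{x\sim P}[F(x)]\Big)^{4/5}\Big(\E_{x\sim P}[D(x)]\Big)^{1/5}
\leq\big(\E|\G|\big)^{4/5}\,2^{m/5}.
\]
Raising both sides to the fifth power gives $\beta\leq2^m(\E|\G|)^4$.
\end{proof}

\end{document}
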